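\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\sq}{\mathsf q}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[A sharp remainder in the volume inequality]{A sharp remainder in the volume inequality for 3-manifolds with minimal boundary}
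\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agol, Storm and Thurston showed that a compact 3-manifold with minimal boundary and scalar curvature at least $-6$ has at least the volume of its hyperbolic guts. For irreducible manifolds we add a remainder term. The excess volume is at least $1/(16+\eps)$ times the squared $L^2$ distance between the two metrics, measured off a set whose capacity is bounded linearly by the excess. The squared $W^{1,2}$ distance is also bounded linearly. The number $16$ is optimal, and no constant depends on the manifold.
\end{abstract}

\maketitle

\section{Introduction}

This paper adds a remainder term, with the best possible constant, to the volume inequality of Agol, Storm and Thurston \cite{AST}. Their theorem concerns a compact 3-manifold $(X,g)$ with minimal boundary and scalar curvature $R\ge-6$. It says that the \emph{excess}
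\[
\delta=\Vol(X,g)-\tfrac12V_3\|DX\|
\]
is nonnegative, and vanishes only when $g$ is hyperbolic with geodesic boundary. Here $DX$ is the double, $\|\cdot\|$ is the Gromov norm, and $V_3$ is the volume of the regular ideal tetrahedron. The subtracted term is the volume of a hyperbolic manifold $(N,\nu)$, the guts of $X$. For closed $X$ the inequality is due to Perelman.

Our main result, Theorem \ref{main}, says how far from hyperbolic a metric with a given excess can be. If $X$ is irreducible and $\eps>0$, there is an embedding $\phi:N-Z\to X$ which distorts the metric by at most $\eps$, such that
\[
\Vol(X,g)\ \ge\ \tfrac12V_3\|DX\|+\frac1{16+\eps}\int_{N-Z}|\phi^*g-\nu|^2 .
\]
The capacity of $Z$, the volume missed by $\phi$, and the Dirichlet integral of $\phi^*g-\nu$ are at most $C(\eps)\delta$. There is no smallness assumption on $\delta$, and $C(\eps)$ does not depend on the topology, volume or injectivity radius of $X$ or $N$. The guts may have cusps, and need not be homeomorphic to $X$. Theorem \ref{sharp} shows that $16$ cannot be lowered. Irreducibility is automatic when $g$ is hyperbolic, so the volume bounds of \cite{AST} for closed Haken manifolds and compact convex cores acquire the same remainder.

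The inequality of \cite{AST} has been extended to certain noncompact manifolds by Jiang and Vargas Pallete \cite{JV}, and McCormick \cite{McC} has a version for spherical boundary with a mean curvature term. Less is known about its stability. Metrics that are close to $\nu$ in a smooth topology can be treated by the second variation \cite{Koiso,BCG91}. Kazaras, Song and Xu \cite{KSX} showed that small excess does not imply closeness in the Gromov--Hausdorff or intrinsic flat sense, so some set $Z$ has to be removed. They asked for a stability statement of this kind, in the spirit of the theorems of Song \cite{Song} for volume entropy and of Dong and Song \cite{DS} for mass. Recently Mondal and Yau \cite{MY} used Ricci flow to treat a sequence of metrics with $\delta\to0$ on a fixed closed hyperbolic manifold. They obtain convergence after excision and reparametrization, and they bound linearly in $\delta$ the volume of the set that the flow compresses. As far as we know, neither the optimal rate for the metric itself nor an estimate uniform in the manifold was known, even in the closed case.

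The proof has two parts. The first gives a linear estimate with some universal constant. We apply Stern's level set formula \cite{Stern} to the Green function of the universal cover, following the use of Green functions by Munteanu and Wang \cite{MW}. We normalize at the critical exponent, as Patterson does for Poincar\'e series \cite{Pat}. The resulting measures are fed into the barycenter method of Besson, Courtois and Gallot \cite{BCG95}, and we keep all the error terms. The second part finds the constant. We subtract from $g$ the low frequency, transverse traceless part of $g-\nu$, and apply the volume inequality to the new metric.

Section 2 states the results. Sections 3--5 prove the linear estimate, and Sections 6 and 7 prove the main theorem. Section 8 shows that the constant is optimal. Section 9 discusses reducible manifolds, which our theorem does not cover.

\section{Definitions and statement of the results}

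All 3-manifolds are orientable and all metrics are smooth. The double of a closed manifold consists of two copies of it. Let $X$ be compact and irreducible. If $\partial X$ is incompressible or empty, the hyperbolic pieces in the geometric decomposition of $DX$ form the double of a complete finite volume hyperbolic manifold $(N,\nu)$ with geodesic boundary. We call $N$ the \emph{guts} of $X$. It may be empty or disconnected. If $\partial X$ is compressible, we cut $X$ along discs until the boundary is incompressible, and take the guts of the result. In all cases $\Vol(N,\nu)=\frac12V_3\|DX\|$ \cite{Soma}.

Norms, derivatives and integrals on $N$ refer to $\nu$. The \emph{capacity} of a closed set $Z\subset N$ is
\[
\Capa(Z)=\inf\Big\{\int_N\psi^2+|\nabla\psi|^2:\ \psi\text{ Lipschitz},\ \psi\ge1\text{ on }Z\Big\}.
\]
It is at least $\Vol(Z)$.

\begin{theorem}\label{main}
For each $\eps\in(0,\frac12)$ there is a constant $C(\eps)$ with the following property. Let $(X,g)$ be a compact irreducible 3-manifold with $R\ge-6$ whose boundary is minimal or empty. Let $(N,\nu)$ be its guts, and $\delta=\Vol(X,g)-\Vol(N,\nu)$. Then there are a closed set $Z\subset N$ and a smooth embedding $\phi:N-Z\to X$ such that $h=\phi^*g-\nu$ satisfies $|h|\le\eps$,
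\begin{equation}\label{remainder}
\Vol(X,g)\ge\Vol(N,\nu)+\frac1{16+\eps}\int_{N-Z}|h|^2,
\end{equation}
and
\begin{equation}\label{errors}
\int_{N-Z}|\nabla h|^2+\Capa(Z)+\Vol\big(X-\phi(N-Z)\big)\le C(\eps)\,\delta .
\end{equation}
If $\partial X$ is incompressible, then $\phi$ takes $\partial N-Z$ into $\partial X$.
\end{theorem}

\begin{theorem}\label{sharp}
Let $X=N$ be the double of a compact hyperbolic 3-manifold with nonempty geodesic boundary. There is a smooth family of metrics $g_t$ with $g_0=\nu$, $R(g_t)=-6$, and excess $\delta_t>0$ for small $t\ne0$, with the following property. If $(Z_t,\phi_t)$ satisfy $|h_t|\le\frac12$ and satisfy \eqref{errors} with any constant independent of $t$, then
\[
\liminf_{t\to0}\ \frac1{\delta_t}\int_{N-Z_t}|h_t|^2\ge16 .
\]
\end{theorem}

The capacity bound implies the kind of area bound used in \cite{Song,DS}.

\begin{cor}
In Theorem \ref{main} one may take $Z$ to be bounded by a smooth surface of area at most $C(\eps)\delta$. If $N$ is compact, one may also arrange that this area is at most $C(\eps,N)\delta^2$ and that $\Vol(Z)\le C(\eps,N)\delta^3$.
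\end{cor}

\begin{proof}
We may assume $\delta>0$. Choose a smooth $\psi\ge0$ with $\psi\ge1$ on $Z$ and $\|\psi\|_{W^{1,2}}^2\le C(\eps)\delta$. Replace $Z$ by $\{\psi\ge t\}$ for a regular value $t\in(\frac12,1)$. This only changes $C(\eps)$. By the coarea formula we can choose $t$ with
\[
\Area\{\psi=t\}\le2\int_{\{\psi>1/2\}}|\nabla\psi|\le\min\{4\|\psi\|_2,\,16\|\psi\|_6^3\}\,\|\nabla\psi\|_2 .
\]
Also $\Vol\{\psi\ge t\}\le64\|\psi\|_6^6$. For compact $N$ apply the Sobolev inequality.
\end{proof}

A hyperbolic manifold contains no minimal sphere or projective plane. If it is compact with minimal boundary, it is therefore irreducible \cite{MSY}.

\begin{cor}
Let $X$ be a closed hyperbolic 3-manifold, and $N$ the guts of the manifold obtained by cutting $X$ along an incompressible surface. Or let $X$ be the compact convex core of a hyperbolic 3-manifold, and $N$ its guts. Then the estimates of Theorem \ref{main} hold with $\delta=\Vol(X)-\Vol(N)$, for an immersion $\phi$ which is injective away from $\partial N$.
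\end{cor}

\begin{proof}
In the first case, cut along a least area representative of the surface. In the second, $X$ contains a manifold with minimal boundary and the same guts \cite[\S8]{AST}. Apply Theorem \ref{main}.
\end{proof}

\noindent\textbf{The closed setting.} Until the last step of Section 7, $(M,g)$ is closed, connected and irreducible, with $R\ge-6$ and nonempty guts $(N,\nu)$, and $\delta=\Vol(M,g)-\Vol(N,\nu)$. So $\tM$ is contractible and $\pi_1M$ is not amenable. We regard $N$ as the interior of a compact submanifold of $M$ bounded by incompressible tori, with the rays of each cusp being the lines of a collar.

To handle doubles, we allow an involution $\tau$ of $M$, possibly trivial, which preserves $g$, $N$ and $\nu$. Let $\Gamma$ be the group of all lifts of $1$ and $\tau$ to $\tM$. Everything we construct on $M$ or $N$ will be $\tau$-equivariant. The positive constants $C,c$, and those implied by $O(\cdot)$ in Sections 4--6, are universal.

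\section{Level sets of the Green function}

For a function $w$ on $\tM$ put
\[
q=|\nabla w|,\qquad B=\nabla^2w-q^2g+dw\otimes dw,\qquad I(w)=\frac{|B|^2}{1+q}+6q^3+Rq .
\]
A Busemann function on $\HH^3$ has $q=1$, $B=0$ and $I=0$.

\begin{prop}\label{green}
For each $\eta>0$ there are smooth functions $w_\gamma$ on $\tM$, for $\gamma\in\Gamma$, with the following properties. We have $w_\gamma=w_1\circ\gamma^{-1}$, and the derivatives of $w_1$ of each positive order are bounded. The functions $p_\gamma=e^{-2w_\gamma}$ are less than $\frac12$ and have sum $1$. Finally,
\[
\int_M\sum_\gamma p_\gamma\,I(w_\gamma)\le\eta .
\]
\end{prop}

\begin{proof}
In this proof $K$ denotes constants that may depend on $(M,g)$. The bottom of the spectrum of $\tM$ is positive \cite{Brooks}. So there is a minimal positive Green function $G$, with a pole $o$ and flux one. It is square integrable away from $o$, so it tends to $0$ at infinity by the Harnack inequality. Its regular level sets $\Sigma_t$ are compact, and $\int_{\Sigma_t}|\nabla G|=1$.

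Since $\tM$ is contractible, each component of $\Sigma_t$ bounds a compact region. This region contains $o$, by the maximum principle. Two such regions would be nested, with $G$ constant between their boundaries. Hence $\Sigma_t$ is connected, and its Euler characteristic is at most $2$.

Choose a smooth positive function $F$ equal to $G$ on $\{G\le1\}$, and let $w=-\frac12\log F$. By the Harnack inequality and interior estimates, the derivatives of $w$ of each positive order are bounded.

Let $\psi\ge0$ be smooth with compact support in $(0,1)$. Stern's argument \cite{Stern} gives
\begin{equation}\label{stern}
\int_{\{\nabla G\ne0\}}\psi(G)\,\frac{|\nabla^2G|^2+R|\nabla G|^2}{|\nabla G|}\le8\pi\int_0^1\psi\,dt+2\int\psi''(G)|\nabla G|^3 .
\end{equation}
We recall it. Put $\varrho=(|\nabla G|^2+\kappa)^{1/2}$ with $\kappa>0$. Bochner's formula gives $\Delta\varrho\ge-K|\nabla G|$ away from $o$. Along a regular level set, with Gauss curvature $K_\Sigma$, Bochner's formula and the Gauss equation give
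\[
2\varrho\,\Delta\varrho\ge|\nabla^2G|^2+(R-2K_\Sigma)|\nabla G|^2 .
\]
In the identity $\int\psi(G)\Delta\varrho=\int\varrho\,\psi''(G)|\nabla G|^2$, use the first bound over an open set of values of small measure containing the critical values, and the second bound elsewhere. Let $\kappa\to0$, apply the coarea and Gauss--Bonnet formulas, and let the small measure tend to $0$. This proves \eqref{stern}.

On $\{G<1\}$ we have $\tr B=0$, $|\nabla G|=2Gq$, and
\[
\nabla^2G=-2G\,(B+q^2g-3\,dw\otimes dw).
\]
Since $B(\nabla w,\nabla w)=q\langle\nabla w,\nabla q\rangle$, the fraction in \eqref{stern} equals
\[
2G\Big(\frac{|B|^2}q+6q^3+Rq\Big)+6\langle\nabla G,\nabla q\rangle .
\]
We have $\int\psi(G)\langle\nabla G,\nabla q\rangle=-\int\psi'(G)\,q\,|\nabla G|^2$, and $I(w)=0$ almost everywhere on $\{\nabla G=0\}$. Using $q\le K$ and the flux identity, we obtain
\begin{equation}\label{tested}
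\int\psi(G)\,G\,I(w)\le K\int_0^1\big(\psi+|\psi'|+t|\psi''|\big)\,dt .
\end{equation}

Let $0<s<1$. The flux identity gives $\int_{\{G<1\}}G^{s-1}|\nabla G|^2=1/s$. So $\int F^{1+s}$ is finite, by the spectral gap applied to $\min(G,1)^{(1+s)/2}$. It is at least $1/(Ks)$, because $q\le K$. In \eqref{tested} take $\psi(t)=t^s$, cut off on $[\frac12,\frac34]$ and on $[t_0,2t_0]$, and let $t_0\to0$. The right side is bounded independently of $s$ and $t_0$, and $I(w)$ is bounded. Hence
\begin{equation}\label{bounded}
\int_{\tM}F^{1+s}I(w)\le K\qquad\text{for all }s\in(0,1).
\end{equation}

Put $\sigma_s=\sum_\gamma F^{1+s}\circ\gamma^{-1}$. This is a smooth function on $M$, and the derivatives of $\log\sigma_s$ are bounded independently of $s$. Its mean $\bar\sigma_s$ tends to infinity as $s\to0$. Since $F$ is harmonic off a compact set, $|\Delta\sigma_s|\le Ks\,\sigma_s+K$. So every limit of $\sigma_s/\bar\sigma_s$ is harmonic on $M$, and therefore $\sigma_s/\bar\sigma_s\to1$ smoothly.

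Define $p_\gamma=F^{1+s}\circ\gamma^{-1}/\sigma_s$. Then $\sup p_\gamma\to0$, and
\[
w_\gamma=(1+s)\,w\circ\gamma^{-1}+\tfrac12\log\sigma_s .
\]
Thus $I(w_\gamma)-I(w)\circ\gamma^{-1}\to0$ uniformly. Write \eqref{bounded} as an integral over $M$ and divide by $\bar\sigma_s$. This gives $\limsup_{s\to0}\int_M\sum p_\gamma I(w_\gamma)\le0$, so any small $s$ will do.
\end{proof}

From now on $\EE$ denotes the average over $\gamma$ with weights $p_\gamma(x)$. The quantities $q$ and $B$ refer to $w_\gamma$, and we write $a=dw_\gamma$.

\section{The barycenter map}

Let $\HH_v$ run over the components of the preimage of $N$ in $\tM$. Each is a copy of $\HH^3$. We first choose points $\theta_v(\gamma)\in\partial_\infty\HH_v$, equivariantly in $(v,\gamma)$.

If $N=M$, let $\theta_v(\gamma)=\gamma\theta_0$, where $\theta_0$ has trivial stabilizer. Otherwise $\tM-\HH_v$ is a disjoint union of closed half-spaces, one for each parabolic point of $\HH_v$. Let $\pi_v:\tM\to\HH_v\cup\partial_\infty\HH_v$ be the continuous map which is the identity on $\HH_v$ and sends each half-space to its parabolic point. Fix a point $o'$ outside all the $\HH_v$, and let $\theta_v(\gamma)=\pi_v(\gamma o')$.

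The probability measure with mass $p_\gamma(x)$ placed at each $\theta_v(\gamma)$ has infinitely many atoms. Let $U_v\subset\tM$ be the open set of $x$ for which every atom has mass less than $\frac12$. These sets are disjoint. Indeed, if $v\ne v'$, the half-space of $v$ containing $\HH_{v'}$ and the half-space of $v'$ containing $\HH_v$ cover $\tM$, so one of them carries mass at least $\frac12$.

Let $\xi=\xi_\gamma(y)$ be the gradient at $y\in\HH_v$ of the Busemann function of $\theta_v(\gamma)$. It is the unit vector pointing away from that point, and $\nabla\xi=\Pi:=\mathrm I-\xi\xi^T$. For $x\in U_v$ there is a unique point $f(x)\in\HH_v$ at which $\EE\,\xi=0$, the barycenter \cite{DE,BCG95}. Put $H=\EE[\xi\xi^T]$ at $f(x)$. Then $\tr H=1$ and $\mathrm I-H>0$. So $f$ is smooth, and $A=df$ satisfies
\begin{equation}\label{df}
(\mathrm I-H)A=2\,\EE[\xi a^T].
\end{equation}
By equivariance we get a map $f:U\to N$ on an open set $U\subset M$.

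\begin{lem}
The map $f$ is onto.
\end{lem}

\begin{proof}
If $N=M$, then $U=M$ and $f$ is homotopic to the identity. Otherwise fix $y\in\HH_v$, and let $n(z)$ be the unit vector at $y$ pointing away from $z$. Put
\[
\Xi(x)=\sum_\gamma p_\gamma(x)\,n(\pi_v(\gamma o')).
\]
If $\Xi(x)=0$, no atom has mass $\frac12$ or more, since there are more than two atoms. Then $x\in U_v$ and $f(x)=y$. So it is enough to find a zero of $\Xi$.

Fix $D$, and let $x\to\infty$ in $\tM$ with $d(x,x')\le D$. We claim that $n(\pi_vx)-n(\pi_vx')\to0$. If $\pi_vx\ne\pi_vx'$, a shortest path from $x$ to $x'$ meets $\HH_v$. So $x,x'\in\lambda K$, where $K$ is a fixed compact set and $\lambda\to\infty$ in the stabilizer of $\HH_v$. The convex hull of $\pi_v(K)$ lies within bounded distance of finitely many rays ending at parabolic points. It therefore projects properly to $N$, and its translates by $\lambda$ leave every ball about $y$. So the geodesic from $\pi_vx$ to $\pi_vx'$ subtends a small angle at $y$, which proves the claim.

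By cocompactness, the total weight of the $\gamma$ with $d(x,\gamma o')>D$ tends to $0$ as $D\to\infty$, uniformly in $x$. Hence $\Xi-n\circ\pi_v\to0$ at infinity. The map $n\circ\pi_v$ is continuous on $\tM-\{y\}$ and has degree $\pm1$ on a small sphere about $y$. It has the same degree on the boundary of a large compact domain, so $\Xi$ vanishes somewhere.
\end{proof}

Let $J=|\det A|$ on $U$, and $J=0$ elsewhere. Define
\[
\cE=\EE[q^3]-J+\tfrac12\EE[(q-1)^2(q+2)]=\EE\big[\tfrac32q^3-\tfrac32q+1\big]-J .
\]
On $U$ put
\[
e=a-A^T\xi,\qquad \Theta=|H-\tfrac13\mathrm I|+|A^TA-\mathrm I|+|\EE q-1| .
\]
The next lemma is a quantitative form of the Jacobian estimate of \cite{BCG95}.

\begin{lem}\label{algebra}
Everywhere on $M$ we have $J\le\EE[q^3]\le C(1+\cE)$ and $\cE\ge\EE[(q-1)^2]$. There is $c_0>0$ such that every point with $\cE\le c_0$ lies in $U$ and satisfies $\Theta^2+\EE|e|^2\le C\cE$.
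\end{lem}

\begin{proof}
The first sentence follows from the definition of $\cE$ once we know that $J\le\EE[q^3]$. If $J=0$ then $\cE\ge1-1/\sqrt3$. So we may assume $J>0$, and then $H$ is invertible. Define a matrix $S$ and a vector $r=r_\gamma$ by
\[
a=\tfrac1{\sqrt3}SH^{-1/2}\xi+r,\qquad \EE[\xi r^T]=0 .
\]
Then $\EE[q^2]=\frac13|S|^2+\EE|r|^2$, and $A=\frac2{\sqrt3}(\mathrm I-H)^{-1}H^{1/2}S^T$ by \eqref{df}. The elementary symmetric functions of $H$ satisfy $3s_3\le s_2^2$ and $s_2=\frac13-\frac12|H-\frac13\mathrm I|^2$. Therefore
\[
\frac J{|\det S|}=\frac{8\sqrt{s_3}}{3\sqrt3\,(s_2-s_3)}\le\frac8{9-3s_2}=\frac1{1+\frac3{16}|H-\frac13\mathrm I|^2}.
\]
This gives the chain
\[
J\le\big(1+\tfrac3{16}|H-\tfrac13\mathrm I|^2\big)J\le|\det S|\le\big(\tfrac13|S|^2\big)^{3/2}\le(\EE[q^2])^{3/2}\le\EE[q^3],
\]
whose ends differ by at most $\cE$.

Suppose $\cE$ is small. Then $\EE q$ and $\EE[q^2]$ are $1+O(\sqrt\cE)$, and so is every term of the chain. The first gap gives $|H-\frac13\mathrm I|^2\le C\cE$. The third gap is that of the arithmetic--geometric mean inequality for the eigenvalues of $SS^T$, and gives $|SS^T-\mathrm I|^2\le C\cE$. The fourth gives $\EE|r|^2\le C\cE$. Hence $A=S^T+O(\sqrt\cE)$ and $e=r+O(\sqrt\cE)$, and the lemma follows.
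\end{proof}

Put $\cB=\EE[|B|^2/(1+q)]$. Then
\[
\tfrac14\EE[I(w_\gamma)]=\cE+J-1+\tfrac14\cB+\tfrac14(R+6)\,\EE q .
\]
Proposition \ref{green} and the area formula now give
\begin{equation}\label{master}
\int_M\Big(\cE+\tfrac14\cB+\tfrac14(R+6)\,\EE q\Big)+\int_N\big(\#f^{-1}(y)-1\big)\le\delta+\frac\eta4 .
\end{equation}
Every term on the left is nonnegative. Letting $\eta\to0$ recovers the inequality $\delta\ge0$. From now on we assume $\delta>0$ and take $\eta=\delta$.

\section{A linear estimate}

We shall use the following identity for a compactly supported symmetric 2-tensor $k$ on a hyperbolic 3-manifold, with traceless part $k^\circ$ \cite{Koiso}:
\begin{equation}\label{koiso}
\int|\nabla k|^2=\int\tfrac12|\nabla_ik_{jl}-\nabla_jk_{il}|^2+|\dv k|^2+3|k^\circ|^2 .
\end{equation}

\begin{prop}\label{linear}
There are an open set $\Omega\subset N$, an embedding $\phi:\Omega\to M$, and a smooth function $\chi_0:N\to[0,1]$ with compact support in $\Omega$, such that $h=\phi^*g-\nu$ satisfies $|h|\le\frac1{10}$ and
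\begin{gather*}
\int_\Omega\big(|h|^2+|\nabla h|^2+|\nabla\chi_0|^2+(R\circ\phi+6)\big)\le C\delta,\\
\Vol\{\chi_0<1\}+\Vol(M-\phi(\Omega))\le C\delta .
\end{gather*}
\end{prop}

\begin{proof}
Let $\omega=(\cE+\cB)^{1/2}$, so that $\int_M\omega^2\le C\delta$. Let $W_1\supset W_2\supset W_3$ be the subsets of $U$ where $\Theta$ is less than $\frac1{20}$, $\frac1{40}$ and $\frac1{80}$ respectively. The mass of an atom is at most the largest eigenvalue of $H$, which on $W_1$ is at most $\frac13+\frac1{20}$. So $W_1$ has compact closure in $U$. By Lemma \ref{algebra}, $\cE\ge c$ outside $W_3$, and
\begin{equation}\label{bad}
\int_{M-W_3}(1+J+\omega^2)\le C\delta .
\end{equation}

On $W_1$ we have
\begin{equation}\label{small}
\Theta+\EE|e|+\EE|e|^2+\EE|B|\le C\omega .
\end{equation}
For the last term, use $(\EE|B|)^2\le\cB\,(1+\EE q)$. For the others, use Lemma \ref{algebra} if $\cE\le c_0$. If $\cE>c_0$, use $|e|\le q+C$ and $(\EE[q^2])^2\le\EE q\cdot\EE[q^3]\le C\cE$.

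We next compute the second derivative of $f$ on $W_1$. Subscripts refer to a $g$-orthonormal frame. Equation \eqref{df} reads $\EE[\Pi f_i-2a_i\xi]=0$. Differentiating it, with $dp_\gamma=-2p_\gamma a$, gives
\begin{align*}
(\mathrm I-H)f_{ij}=\EE\big[&(\xi_i+2a_i)\Pi f_j+2a_j\Pi f_i\\
&+(\langle\Pi f_i,f_j\rangle+2\nabla^2_{ij}w_\gamma-4a_ia_j)\,\xi\big],
\end{align*}
where $\xi_i=\langle\xi,f_i\rangle$. By \eqref{small}, we make an error $O(\omega)$ if we replace $a_i$ by $\xi_i$, and replace both $\nabla_{ij}^2w_\gamma$ and $\langle\Pi f_i,f_j\rangle$ by $g_{ij}-\xi_i\xi_j$. The terms linear in $\xi$ then have mean zero, and the others add up to $-12\,\EE[\xi_i\xi_j\xi]$. Hence
\[
\langle f_{ij},f_l\rangle=-18\,T_{ijl}+O(\omega),\qquad T_{ijl}=\EE[\xi_i\xi_j\xi_l].
\]

On $W_1$ the metric $f^*\nu$ is hyperbolic, and $h=g-f^*\nu$ has norm at most $\min\{\frac1{10},C\omega\}$. The connections of $f^*\nu$ and $g$ differ by $A^{-1}f_{ij}$. So, for the connection of $f^*\nu$,
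\begin{equation}\label{dh}
\nabla h=36\,T+O(\omega).
\end{equation}
We have no pointwise bound showing that $T$ is small. But $T$ is bounded and totally symmetric, and it is traceless for $f^*\nu$ because $\EE\,\xi=0$. So it does not contribute to the right side of \eqref{koiso}.

To use this we need cutoffs. On $W_1$ we have $|\nabla H|\le C$, $|f_{ij}|\le C(1+\omega)$, and
\[
|\nabla\EE q|\le\EE|\nabla^2w_\gamma|+2\,\EE[q^2]\le C(1+\omega).
\]
Thus $|\nabla\Theta|\le C(1+\omega)$. For $i=1,2$, let $\chi_i\in[0,1]$ be a fixed Lipschitz function of $\Theta$ which equals $1$ on $W_{i+1}$ and has compact support in $W_i$. By \eqref{bad}, $\int|\nabla\chi_i|^2\le C\delta$. Applying \eqref{koiso} to $\chi_1h$ and using \eqref{dh} gives
\[
\int_{W_2}|h|^2+|\nabla h|^2\le C\int_M\omega^2+|\nabla\chi_1|^2\le C\delta .
\]
Also $\int_{W_2}(R+6)\le C\delta$ by \eqref{master}, since $\EE q\ge\frac12$ there.

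It remains to invert $f$. For $y\in N$ let $m_1(y)\ge m_2(y)$ be the two largest values of $\chi_2$ on $f^{-1}(y)$, counted with multiplicity, a missing value being $0$. Since $f$ is a local diffeomorphism near the compact support of $\chi_2$, the $m_i$ are Lipschitz with compact support. The area formula gives $\int_N|\nabla m_i|^2\le C\delta$. Let $\Omega=\{m_1>m_2\}$, and let $\phi(y)\in W_2$ be the preimage at which $m_1(y)$ is attained. This is a smooth section of $f$, and hence an embedding.

We have $m_1-m_2=1$ at every $y$ whose only preimage lies in $W_3$. By \eqref{master}, the integral of $\#f^{-1}$ over $\{\#f^{-1}\ge2\}$ is at most $C\delta$. Together with \eqref{bad} and the surjectivity of $f$, this bounds the volumes of $\{m_1-m_2<1\}$ and of $M-\phi(\Omega)$ by $C\delta$. To obtain $\chi_0$, smooth $m_1-m_2$ slightly and compose with a function that is $0$ below $\frac13$ and $1$ above $\frac23$.
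\end{proof}

\noindent\textbf{Remark.} Take $Z=(N-\Omega)\cup\{|h|\ge\eps\}$ and the test function $1-\chi_0+\chi_0|h|/\eps$. This already proves the closed case of Theorem \ref{main} with $C(\eps)=C/\eps^2$, but with an unspecified universal constant in place of $16+\eps$.

\section{Deforming the metric}

We begin with a standard expansion; see \cite[Ch.~4]{Besse} for the first and second variations. For $\frac13\nu\le\nu+h\le3\nu$,
\begin{gather*}
(R(\nu+h)+6)\,dV_{\nu+h}=(\dv\cA(h)+\cL(h))\,dV_\nu,\\
\cA(h)=c_1(h)*\nabla h,\qquad \cL(h)=c_2(h)+c_3(h)*\nabla h*\nabla h .
\end{gather*}
Here the $c_i$ are universal smooth functions and $*$ denotes a contraction. We have $c_1(0)*\nabla h=\dv h-d\tr h$ and $c_2(h)=2\tr h+O(|h|^2)$. So the linearized scalar curvature is
\[
\dot R(h)=\dv\dv h-\Delta\tr h+2\tr h .
\]
The function $\cL_0=\cL-4\,dV_{\nu+h}/dV_\nu$ is a first order Lagrangian for $\int(R+2)\,dV$. Hyperbolic metrics are critical for it, and
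\begin{equation}\label{expand}
\cL_0(h)=-4+\sq(h,h)+c_4(h)+c_5(h)*\nabla h*\nabla h .
\end{equation}
Here $\sq$ is a parallel symmetric bilinear form in $(h,\nabla h)$, and $c_4$, $c_5$ vanish at $0$ to orders three and one. A tensor $k$ is \emph{TT} if $\tr k=0$ and $\dv k=0$. For such $k$, and compactly supported $h$, the second variation formula says
\begin{equation}\label{second}
\int\sq(h,k)=-\tfrac14\langle h,Lk\rangle,\qquad L=\nabla^*\nabla-2 ,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the $L^2$ product. Since $N$ is complete, \eqref{koiso} and \eqref{second} extend by density to the corresponding Sobolev spaces. By \eqref{koiso}, $L\ge1$ on TT tensors.

Now identify $\Omega$ with $\phi(\Omega)\subset M$, so that $g=\nu+h$ there. We only control $|\nabla h|^2$ in $L^1$, which is not enough to control a conformal change. The next lemma removes the set where it concentrates.

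\begin{lem}\label{cutoff}
There is a smooth $\chi:N\to[0,1]$ with compact support in $\Omega$ and $\Vol\{\chi<1\}\le C\delta$, with the following property. Let $\Lambda_0=|h|+|\nabla h|+|\nabla\chi|$ on the support of $\chi$, and $\Lambda_0=0$ elsewhere. Then
\[
\int\Lambda_0^2\le C\delta,\qquad \int\Lambda_0^2\psi^2\le C\int_M\psi^2+|\nabla\psi|^2\quad\text{for all }\psi\in C^\infty(M).
\]
\end{lem}

\begin{proof}
Choose a smooth $\rho\ge0$ on $M$ with $\int\rho\le C\delta$, which equals $|h|^2+|\nabla h|^2+|\nabla\chi_0|^2$ on the support of $\chi_0$. Solve $\Phi-\Delta_g\Phi=\rho$ on $M$. Then $\Phi\ge0$ and $\int\Phi\le C\delta$. Multiplying by $e^{-\Phi}\psi^2$ gives
\[
\int e^{-\Phi}(\rho+|\nabla\Phi|^2)\psi^2=\int e^{-\Phi}\big(\Phi\psi^2+2\psi\,g(\nabla\psi,\nabla\Phi)\big).
\]
For $\psi=1$ the right side is at most $C\delta$. In general it is at most $\int\psi^2+2|\nabla\psi|^2+\frac12e^{-\Phi}|\nabla\Phi|^2\psi^2$. Let $\chi$ be $\chi_0$ times a function of $\Phi$ which is $1$ for $\Phi\le\frac12$ and $0$ for $\Phi\ge1$. Then $\Lambda_0^2\le Ce^{-\Phi}(\rho+|\nabla\Phi|^2)$, and the claims follow.
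\end{proof}

\begin{prop}\label{deform}
Let $0<\alpha\le c$.
\begin{enumerate}
\item[(a)] If $k\in W^{2,2}$ is a smooth TT tensor on $N$ with $|k|+|\nabla k|\le\alpha$, then
\[
2\langle\chi h,Lk\rangle-\langle k,Lk\rangle\le16\,\delta+C\alpha\big(\delta+\|k\|_{W^{1,2}}^2\big).
\]
\item[(b)] If $\zeta$ is a smooth function on $N$ with $|\zeta|+|\nabla\zeta|\le\alpha$, then $|\int\zeta\,\dot R(\chi h)|\le C\alpha\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $v=\chi k$, and consider the metric $g'=g-v$ on $M$. By the volume inequality and scaling, $M$ has no metric with $R\ge0$. So there is $u>0$ with $R(u^4g')=-6$, that is, $-8\Delta_{g'}u+R(g')u=-6u^5$. The volume inequality for $u^4g'$ gives
\[
\int_M\big(8|\nabla u|_{g'}^2+R(g')u^2+2u^6\big)dV_{g'}=-4\int_Mu^6\,dV_{g'}\le-4\Vol(N).
\]
Write $Ru^2+2u^6=(R+6)u^2-4+2(u^2-1)^2(u^2+2)$, and subtract the inequality $\int((R(g)+6)u^2-4)\,dV_g\ge-4\Vol(M,g)$. With $D=\int_M|\nabla u|^2+(u^2-1)^2$, we get
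\begin{equation}\label{compare}
4\delta\ge cD+\int_\Omega[\cL_0]+(u^2-1)[\cL]-2u\,du([\cA]).
\end{equation}
Square brackets denote the value at $h-v$ minus the value at $h$.

Let $\Lambda=\Lambda_0+|k|+|\nabla k|$ and $D'=D+\delta+\|k\|^2_{W^{1,2}}$. Lemma \ref{cutoff} with $\psi=u-1$ gives
\[
\int_\Omega\Lambda^2(1+u^2)\le CD' .
\]
On the support of $\chi$ we have
\[
|v|\le\alpha,\qquad |h|+|v|\le C\min\{1,\Lambda\},\qquad |\nabla v|\le C\min\{\Lambda,\alpha(1+\Lambda)\}.
\]
Moreover $\tr v=0$ and $|\dv v|=|k(\nabla\chi)|\le\alpha\Lambda$. Substituting in the formulas for $\cA$, $\cL$ and $\cL_0$ gives
\begin{gather*}
|[\cA]|\le C\alpha\Lambda,\qquad |[\cL]|\le C\alpha(\Lambda+\Lambda^2),\\
\begin{aligned}
[\cL_0]&=-2\sq(h,v)+\sq(v,v)+O(\alpha\Lambda^2)\\
&=-2\sq(\chi h,k)+\chi^2\sq(k,k)+O(\alpha\Lambda^2).
\end{aligned}
\end{gather*}
Also $\int_N(1-\chi^2)|\sq(k,k)|\le C\alpha^2\delta$. So \eqref{compare}, \eqref{second} and the Cauchy--Schwarz inequality give
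\[
4\delta\ge cD+\tfrac12\langle\chi h,Lk\rangle-\tfrac14\langle k,Lk\rangle-C\alpha D' .
\]
For small $\alpha$ the term $cD$ absorbs $C\alpha D$. This proves (a).

(b) Integrate the expansion of $(R+6)\,dV_g$ against $\chi\zeta$, and integrate by parts once. The result is $\int\zeta\,\dot R(\chi h)+O(\alpha\int\Lambda_0^2)$. On the other hand $|\int\chi\zeta(R+6)\,dV_g|\le C\alpha\delta$, by Proposition \ref{linear} and $R+6\ge0$.
\end{proof}

\section{Proof of the main inequality}

We first prove Theorem \ref{main} in the closed setting, with $\delta>0$. Fix a small $r>0$, and then a much smaller $\alpha>0$. Constants $C_r$ may depend on $r$ only.

\smallskip
\emph{Step 1: truncation and smoothing.} Let $\bar h=\chi h$, so that $\|\bar h\|_{W^{1,2}}^2\le C\delta$. For $\beta>0$ put $h_\beta=\min\{1,\beta/|\bar h|\}\,\bar h$. Then $|h_\beta|\le\beta$ and $\|h_\beta\|_{W^{1,2}}^2\le C\delta$. Since $\int_0^\infty\|\bar h-h_\beta\|_1\,d\beta=\frac12\|\bar h\|_2^2$, there is $\beta\in[\alpha e^{-1/\alpha},\alpha]$ with
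\begin{equation}\label{level}
\beta\,\|\bar h-h_\beta\|_1\le C\alpha\delta .
\end{equation}

Let $P=e^{-r(\Delta_L+6)}$, where $\Delta_L$ is the Lichnerowicz Laplacian of $N$. On traceless symmetric tensors $\Delta_L+6=\nabla^*\nabla$, and on functions $\Delta_L=-\Delta$. So on functions and on symmetric tensors we have $0\le P\le1$ in $L^2$, and $P$ does not increase the supremum norm. Since $\nu$ is complete and Einstein, $P$ commutes with trace and divergence. It therefore commutes with $\dot R$, and with the orthogonal projection onto TT tensors. Put $\hat h=Ph_\beta$. The inequality $(1-e^{-x})^2\le x$ gives
\begin{equation}\label{high}
\|h_\beta-\hat h\|_2^2\le Cr\delta .
\end{equation}

\smallskip
\emph{Step 2: decomposition.} Define two functions, a vector field and a tensor by
\begin{align*}
\sigma&=(6-2\Delta)^{-1}\dot R(\hat h),& V&=-(\nabla^*\nabla+2)^{-1}(\dv-\tfrac12d\tr)(\hat h-\sigma\nu),\\
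\zeta&=P(6-2\Delta)^{-1}\sigma,& k&=\hat h-\sigma\nu-\Lie_V\nu .
\end{align*}
Both resolvents have norm at most $1$ on $L^2$ and on $L^\infty$. By interior estimates, $\sigma,\zeta,V,k$ have $C^3$ norm at most $C_r\beta$, and $W^{3,2}$ norm at most $C_r\sqrt\delta$. These constants do not depend on $N$. Indeed, we apply the estimates on unit balls of $\HH^3$, and for the $L^2$ bounds we integrate over the center of the ball in $N$.

We have $\dot R(\sigma\nu)=(6-2\Delta)\sigma$, $\dot R(\Lie_V\nu)=0$, and
\[
(\dv-\tfrac12d\tr)\Lie_V\nu=-(\nabla^*\nabla+2)V .
\]
So $\dot R(k)=0$ and $\dv k=\frac12d\tr k$. Together these give $(4-\Delta)\tr k=0$. Thus $k$ is TT, and it is the TT projection of $\hat h$. Hence $k=Pk_0$, where $k_0$ is the TT projection of $h_\beta$.

\smallskip
\emph{Step 3: estimates for $k$ and $\sigma$.} On TT tensors $P$ is a function of $L$, with $0\le P\le1\le L$. So
\[
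\langle h_\beta,Lk\rangle=\langle k_0,LPk_0\rangle\ge\langle k,Lk\rangle\ge\|k\|_2^2 .
\]
By \eqref{level}, $|\langle\bar h-h_\beta,Lk\rangle|\le C_r\alpha\delta$. Proposition \ref{deform}(a), with $C_r\alpha$ in place of $\alpha$, now gives
\begin{equation}\label{ttbound}
\|k\|_2^2\le(16+C_r\alpha)\,\delta .
\end{equation}
Similarly $\|\sigma\|_2^2=\langle h_\beta,\dot R^*\zeta\rangle$, where $\dot R^*$ is the formal adjoint. By \eqref{level} and Proposition \ref{deform}(b),
\begin{equation}\label{scalarbound}
\|\sigma\|_2^2\le C_r\alpha\delta .
\end{equation}

\smallskip
\emph{Step 4: change of embedding.} Let $Z_0=\{\chi\le\frac12\}\cup\{|\bar h|\ge\beta\}$. The test function $2(1-\chi)+|\bar h|/\beta$ shows that $\Capa(Z_0)\le C\delta/\beta^2$. Off $Z_0$ we have $|h|\le2\beta$ and $h_\beta=\chi h$. So $\int_{N-Z_0}|h-h_\beta|^2\le C\beta^2\delta$.

Let $\Psi_t$ be the flow of $V$, and $\Psi=\Psi_1$. Then $\Psi^*\nu=\nu+\Lie_V\nu+E$, where
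\[
E=\int_0^1(1-t)\,\Psi_t^*(\Lie_V\Lie_V\nu)\,dt .
\]
Thus $\|E\|_{W^{1,2}}\le C_r\beta\sqrt\delta$ and $\|\Psi^*\nu-\nu\|_{C^1}\le C_r\beta$. Put $Z=\Psi(Z_0)$, replace $\phi$ by $\phi\circ\Psi^{-1}$, and call the new difference of metrics $h'$. Off $Z_0$,
\[
\Psi^*h'=g-\Psi^*\nu=k+\sigma\nu+(h-h_\beta)+(h_\beta-\hat h)-E .
\]
So $|h'|\le C_r\alpha$. By \eqref{high}, \eqref{ttbound} and \eqref{scalarbound},
\[
\|h'\|_{L^2(N-Z)}\le\big(4+C\sqrt r+C_r\sqrt\alpha\big)\sqrt\delta .
\]
Choosing $r$, and then $\alpha$, in terms of $\eps$ gives $|h'|\le\eps$ and \eqref{remainder}. Since $\Psi^*h'=h-\Lie_V\nu-E$, we also have $\int|\nabla h'|^2\le C_r\delta$. The other two terms of \eqref{errors} are at most $C\delta/\beta^2$, and $\beta\ge\alpha e^{-1/\alpha}$. This finishes the closed case, with $Z$ and $\phi$ equivariant under $\tau$.

\smallskip
\emph{Step 5: manifolds with boundary.} The conclusions of Theorem \ref{main} add over components, and they persist if we discard part of $X$ without changing the guts. Suppose $\partial X$ is compressible. We compress it and discard the components with empty guts, which include all balls and $I$-bundles. As in \cite[\S8]{AST}, the boundary of what remains is isotopic to an embedded minimal surface \cite{FHS,HS}, with $\partial X$ serving as a barrier. So we may assume that $X$ is connected, that $\partial X$ is incompressible or empty, and that $N\ne\emptyset$. If $\delta=0$, then $X$ is isometric to $N$ by the equality case of \cite{AST} and Mostow rigidity, and we take $Z=\emptyset$. The case left is $\delta>0$ and $\partial X\ne\emptyset$.

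The double $M=DX$ is irreducible, with guts $DN$ and a reflection $\tau$. Near $\partial X$ the doubled metric has the form $dt^2+\gamma_{|t|}$. Following Bray \cite{Bray}, replace $|t|$ by $j^{-1}\ell(jt)$, where $\ell$ is smooth, positive and even, and $\ell(t)=|t|$ for $|t|\ge1$. The new metrics are uniformly Lipschitz, and agree with $g$ outside shrinking collars. Their scalar curvatures are uniformly bounded, since the only large factor, $j\ell''(jt)$, multiplies a mean curvature of size $O(1/j)$.

By \cite[\S4]{AST}, we can then restore $R\ge-6$ with conformal factors that tend to $1$ uniformly and in $W^{1,2}$. These factors come from first eigenfunctions, so they can be taken $\tau$-invariant. We obtain smooth invariant metrics $g_j$ with $R(g_j)\ge-6$, converging to $g$ uniformly and in $W^{1,2}$. Their excesses tend to $2\delta$.

Apply the closed case to $g_j$, with $\eps/2$ in place of $\eps$, and pass to the quotient by $\tau$. This gives embeddings $\phi_j:N-Z_j\to X$ taking boundary to boundary, and tensors $h_j=\phi_j^*g_j-\nu$. The difference $\phi_j^*(g-g_j)$ tends to $0$ uniformly. Its derivative is bounded by $C|\nabla^{g_j}g|+C|\nabla h_j||g-g_j|$, so it tends to $0$ in $L^2$. Since $\delta>0$, the pair $(Z_j,\phi_j)$ satisfies the theorem for $g$ once $j$ is large. \qed

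\section{Optimality of the constant}

We prove Theorem \ref{sharp}. The extremal directions are the traceless Codazzi tensors, which are known to arise from bending along a geodesic surface (see \cite{Laf,JM}). We construct one directly. In this section constants may depend on $N$ and on the constant in \eqref{errors}.

Write $N=DY$, and let $\rho$ be the distance to $\partial Y$. Solve $\Delta u=3u$ on $Y$ with $\partial_\rho u=-1$ on $\partial Y$, and put $k=\nabla^2u-u\nu$. This tensor is traceless, and $\nabla k$ is totally symmetric because the curvature is $-1$. Near $\partial Y$, adding $\sinh\rho$ to $u$ does not change $k$, and gives a solution with zero normal derivative. So $k$ extends smoothly to $N$ by reflection. If $k$ vanished, we would have $\Delta_{\partial Y}u=2u$. Then $u$ would vanish on $\partial Y$, and hence on $Y$, which is impossible. Thus $k$ is a nonzero TT tensor, and $Lk=k$ by \eqref{koiso}.

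Since $\dot R(k)=0$, the implicit function theorem gives metrics $g_t$ conformal to $\nu+tk$, with $R(g_t)=-6$ and $g_t=\nu+tk+O(t^2)$. For these, $\int(R+2)\,dV=-4\Vol(g_t)$. So \eqref{expand} and \eqref{second} give
\begin{equation}\label{deltat}
\delta_t=\tfrac1{16}t^2\|k\|_2^2+O(t^3).
\end{equation}

Let $(Z_t,\phi_t)$ be as in the theorem. We may assume that $\int|h_t|^2=O(t^2)$. On the image of $\phi_t$ consider the hyperbolic metric $\nu'=(\phi_t)_*\nu$, and put
\[
m=\nu'-\nu=tk-(\phi_t)_*h_t+O(t^2).
\]
For small $t$ we have $\frac13\nu\le\nu'\le3\nu$. The connection of $g_t$ differs from that of $\nu$ by $O(t)$, and from that of $\nu'$ by $O(|\nabla h_t|)$. So $\|m\|_{W^{1,2}}=O(t)$. By \eqref{errors}, there is a Lipschitz $\chi:N\to[0,1]$, compactly supported in the image of $\phi_t$, with $\|1-\chi\|_{W^{1,2}}=O(t)$.

Since $\nu'$ is hyperbolic, the derivative of $\int\cL_0$ at $m$ in the direction $\chi k$ vanishes. By \eqref{expand},
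\[
\Big|\int\sq(m,\chi k)\Big|\le C\int|m|^2+|\nabla m|^2+|\nabla\chi|^2=O(t^2).
\]
Moving $\chi$ from $k$ to $m$ costs another $O(t^2)$. So $\langle\chi m,k\rangle=O(t^2)$ by \eqref{second}, and therefore
\[
\langle\chi\,(\phi_t)_*h_t,k\rangle=t\|k\|_2^2+O(t^2).
\]
Computing this product with $\nu'$ instead of $\nu$ changes it by $O(t^2)$, and the $L^2$ norm of $\chi k$ for $\nu'$ is $\|k\|_2+O(t)$. The Cauchy--Schwarz inequality for $\nu'$ now gives $\|h_t\|_2\ge|t|\,\|k\|_2-O(t^2)$. With \eqref{deltat}, this proves Theorem \ref{sharp}. \qed

\section{Conclusion}

The inequality of \cite{AST} holds for reducible manifolds too, and we have not obtained a remainder for them. In the presence of essential spheres, the level sets in Section 3 may have many spherical components. One can cut along minimal spheres and impose Neumann conditions on the Green function, but then the barycenter map need not be onto.

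\begin{conjecture}
Theorem \ref{main} holds for reducible $X$, with $N$ the union of the guts of the irreducible summands.
\end{conjecture}

The choice of $\beta$ in Section 7 makes $C(\eps)$ grow very fast as $\eps\to0$. It would be interesting to know whether the bound $C/\eps^2$ of Section 5 is compatible with the constant $16+\eps$.

\begin{thebibliography}{BCG95}

\bibitem[AST]{AST} I.~Agol, P.~Storm and W.~Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N.~Dunfield, J. Amer. Math. Soc. 20 (2007); arXiv:math/0506338.

\bibitem[Be]{Besse} A.~Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BCG91]{BCG91} G.~Besson, G.~Courtois and S.~Gallot, \emph{Volume et entropie minimale des espaces localement sym\'etriques}, Invent. Math. 103 (1991).

\bibitem[BCG95]{BCG95} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

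\bibitem[Bra]{Bray} H.~Bray, \emph{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001).

\bibitem[Bro]{Brooks} R.~Brooks, \emph{The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. 56 (1981).

\bibitem[DS]{DS} C.~Dong and A.~Song, \emph{Stability of Euclidean 3-space for the positive mass theorem}, Invent. Math. 239 (2025).

\bibitem[DE]{DE} A.~Douady and C.~Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[FHS]{FHS} M.~Freedman, J.~Hass and P.~Scott, \emph{Least area incompressible surfaces in 3-manifolds}, Invent. Math. 71 (1983).

\bibitem[HS]{HS} J.~Hass and P.~Scott, \emph{The existence of least area surfaces in 3-manifolds}, Trans. Amer. Math. Soc. 310 (1988).

\bibitem[JV]{JV} R.~Jiang and F.~Vargas Pallete, \emph{Volume comparison on finite-volume hyperbolic 3-manifolds}, arXiv:2509.03566.

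\bibitem[JM]{JM} D.~Johnson and J.~Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem[KSX]{KSX} D.~Kazaras, A.~Song and K.~Xu, \emph{Scalar curvature and volume entropy of hyperbolic 3-manifolds}, arXiv:2312.00138.

\bibitem[Ko]{Koiso} N.~Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem[La]{Laf} J.~Lafontaine, \emph{Modules de structures conformes plates et cohomologie de groupes discrets}, C. R. Acad. Sci. Paris 297 (1983).

\bibitem[Mc]{McC} S.~McCormick, \emph{Scalar curvature, volume comparison and renormalised volume}, arXiv:2612.12750.

\bibitem[MSY]{MSY} W.~Meeks, L.~Simon and S.-T.~Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982).

\bibitem[MY]{MY} P.~Mondal and S.-T.~Yau, \emph{Volume stability for hyperbolic manifolds and applications to general relativity}, arXiv:2607.27666.

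\bibitem[MW]{MW} O.~Munteanu and J.~Wang, \emph{Comparison theorems for 3D manifolds with scalar curvature bound}, Int. Math. Res. Not. (2023).

\bibitem[Pa]{Pat} S.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. 136 (1976).

\bibitem[Som]{Soma} T.~Soma, \emph{The Gromov invariant of links}, Invent. Math. 64 (1981).

\bibitem[Son]{Song} A.~Song, \emph{Entropy and stability of hyperbolic manifolds}, arXiv:2302.07422.

\bibitem[St]{Stern} D.~Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022).

\end{thebibliography}

\end{document}
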